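\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\St}{\mathcal S}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Strichartz estimates for many-body Schr\"odinger equations\\ with repulsive Coulomb interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
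We prove global-in-time Strichartz estimates without loss, for all non-endpoint admissible pairs, for any number of quantum particles in dimension three or higher interacting through repulsive potentials $Z_{ij}|x_i-x_j|^{-\mu}$, $0<\mu<2$. The masses and the sizes of the couplings are arbitrary, and the Coulomb case is included. The estimates also hold in the mixed norms that control reduced densities. On the full configuration space they fail as soon as one coupling is negative. The proof combines an angular smoothing estimate for clusters, which is stable under tidal forces, with an induction on clusters and an almost orthogonality argument between time scales.
\end{abstract}

\section{Introduction}
\subsection{Main results}

Let $N\ge1$, $d\ge3$ and $0<\mu<2$. On $X=\R^n$, $n=dN$, we study the Hamiltonian
\begin{equation}\label{H}
H=-\sum_{i=1}^N\frac{\Delta_{x_i}}{2m_i}+\sum_{i<j}\frac{Z_{ij}}{|x_i-x_j|^{\mu}}+\sum_{i=1}^N\frac{Z_i}{|x_i|^\mu},\qquad x_i\in\R^d,
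\end{equation}
with masses $m_i>0$ and real couplings. By Hardy's inequality, $H$ is self-adjoint with form domain $H^1(X)$. For $d=3$, $\mu=1$ and $Z_{ij}=q_iq_j$ it describes $N$ charged particles, possibly in the field of one fixed charge.

For a subspace $E\ne\{0\}$ of $X$, of dimension $n_E$, put
\[
L^q_E=L^q(E;L^2(E^\perp)).
\]
Thus $L^q_X=L^q(X)$. We call $(p,q)$ \emph{admissible} for $E$ if
\begin{equation}\label{adm}
2<p\le\infty,\qquad 2\le q<\infty,\qquad 2/p=n_E(1/2-1/q).
\end{equation}

\begin{theorem}\label{thm1}
Suppose that all $Z_{ij}$ and $Z_i$ are non-negative. Let $E,\tilde E$ be non-zero subspaces of $X$, and let $(p,q)$ and $(\tilde p,\tilde q)$ be admissible for $E$ and $\tilde E$, respectively. Then
\begin{align}
\|e^{-itH}u_0\|_{L^p(\R;L^q_E)}&\le C\|u_0\|_{L^2},\label{hom}\\
\Big\|\int_0^te^{-i(t-s)H}F(s)\,ds\Big\|_{L^p(\R;L^q_E)}&\le C\|F\|_{L^{\tilde p'}(\R;L^{\tilde q'}_{\tilde E})}\label{inhom}
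\end{align}
for all $u_0\in L^2$ and $F\in L^{\tilde p'}(\R;L^{\tilde q'}_{\tilde E})\cap L^1_{\rm loc}(\R;L^2)$.
\end{theorem}

The sign condition is also necessary, so the operators \eqref{H} that obey the usual non-endpoint Strichartz estimates are completely characterized.

\begin{theorem}\label{thm2}
If one of the couplings in \eqref{H} is negative, then \eqref{hom} with $E=X$ fails for every admissible pair with $q>2$.
\end{theorem}

\begin{remark}
We do not obtain the endpoint $p=2$. The condition $p>2$ is used in Lemma \ref{lem:CK} and in Subsection \ref{sec:red}. The constants depend on $N$, and no uniformity as $N\to\infty$ is claimed. The proof applies equally to the Hamiltonian with the center of mass removed; see Section \ref{sec:main}.
\end{remark}

Let us compare these statements with earlier work. For the free equation we refer to Keel and Tao \cite{KeTa}. Rodnianski and Schlag \cite{RoSc} treated one-body potentials of size $O(\la x\ra^{-2-\ep})$ by Kato's theory of smooth operators \cite{Kat2}. Potentials that decay more slowly than $|x|^{-2}$ are not perturbations in that sense, and Strichartz estimates can fail for them even when they are non-negative and repulsive \cite{GVV}. Mizutani \cite{Miz}, whose paper is our starting point, proved them for a class of positive slowly decaying potentials, using Nakamura's low energy resolvent bounds \cite{Nak} and an Isozaki--Kitada parametrix. His theorem contains the case $N=1$, $E=X$ of Theorem \ref{thm1}, together with the endpoint. Taira \cite{Tai} added singular potentials in dimension two. Pointwise decay has since been obtained for radial solutions in the repulsive Coulomb field \cite{BTVZ}, and for attractive fields in dimensions one \cite{HoTa} and three \cite{GJZ}. All of these are one-body results.

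For many bodies, the qualitative scattering theory is well developed: asymptotic completeness goes back to Lavine \cite{Lav} for a class of repulsive interactions, and Derezi\'nski \cite{Der} covers $\mu>\sqrt3-1$. Completeness does not give space-time $L^p$ bounds that are uniform over all initial states. Strichartz norms of mixed type have been used locally in time to construct propagators \cite{Yaj}. The closest global result that we know of is due to Hong \cite{Hon}, who assumes that the interactions are small in $L^{d/2,\infty}(\R^d)$; see \cite{HYZZ} for the periodic setting. The potential $Z|x|^{-\mu}$ does not belong to that space for any $Z\neq0$. To our knowledge, Theorem \ref{thm1} is the first global Strichartz estimate for three or more particles with long-range interactions.

As an application, consider the $k$-particle density of $u(t)=e^{-itH}u_0$,
\[
\rho_k(t,x_1,\dots,x_k)=\int|u(t,x)|^2\,dx_{k+1}\cdots dx_N .
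\]
Taking $E=\R^{dk}\times\{0\}$ in Theorem \ref{thm1} gives the following.

\begin{corollary}
If all couplings are non-negative and $(p,q)$ satisfies \eqref{adm} with $n_E=dk$, then $\|\rho_k\|_{L^{p/2}(\R;L^{q/2}(\R^{dk}))}\le C\|u_0\|_{L^2}^2$. In particular, for any system of like charges in $\R^3$,
\[
\sup_{\|u_0\|_{L^2}=1}\ \int_\R\int_{\R^3}\rho_1(t,x)^{5/3}\,dx\,dt<\infty .
\]
\end{corollary}

\subsection{Notation}
We write $\la x\ra=(1+|x|^2)^{1/2}$ and $D=-i\nabla$. The inner product $\la\cdot,\cdot\ra$ is linear in its first entry, and $\|\cdot\|$ is the $L^2$ norm or the operator norm on $L^2$. The indicator of a set $\Omega$ is $\one_\Omega$ or $\one(\Omega)$. The constants in $\lesssim$ and $\simeq$ never depend on the frequency, length or time scales under discussion. For a given $E$ and a given admissible pair we put $\St(I)=L^p(I;L^q_E)$ and $\St'(I)=L^{p'}(I;L^{q'}_E)$, and we omit $I$ if $I=\R$. A self-adjoint operator has the \emph{Strichartz property} if \eqref{hom} holds for all $E$ and all admissible pairs. The case $p=\infty$ is trivial. Finally, $\varphi$ is a smooth radial function with $0\le\varphi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$.

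\subsection{Outline of the proof}
In \cite{Miz} the solution is localized in energy, and low energies are rescaled into a semiclassical problem. For $N$ bodies this is not enough. A cluster can have arbitrarily small internal energy at any total energy, and its internal energy is not conserved. Moreover, the tidal potential exerted on it by the other particles may produce arbitrarily large phases, so it cannot be treated as a source term. Our proof has three parts.

First, let $r$ be the size of a cluster and $\Lambda$ its total squared angular momentum. We show that $r^{-1}(1+\Lambda)^{1/4}$ and $r^{-1/2-\mu/4}$ are Kato smooth, at all energies and in the presence of a tidal potential (Section \ref{sec:smooth}). Only derivatives of the tidal potential in the internal variables enter, so the other particles may move arbitrarily fast.

Second, the commutator of $\Delta$ with an angular cutoff is a product of two such smooth operators. We may therefore localize to a cone in which the cluster splits into subclusters, modify the potential outside this cone, and repeat (Section \ref{sec:main}). After finitely many steps the configuration space is an orthogonal sum, and the potential is singular only where one of the components vanishes.

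Third, we treat these orthogonal systems (Section \ref{sec:orth}). We localize each momentum and change the kinetic energy away from the localized region, so that certain coordinates increase at a definite rate whatever the potential does. These coordinates serve as clocks for the collisions. Strichartz estimates hold on each dyadic time scale defined by the clocks. To sum over the scales, we compare the evolution with that of a time-decaying potential. Because $p>2$, a non-sharp dispersive bound for the latter suffices, as does an error bound in $L^2$ alone.

The dispersive bound is proved in Section \ref{sec:prelim}. Appendix \ref{app} contains two commutator estimates used in Section \ref{sec:smooth}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Smooth perturbations and interpolation}
A closed operator $G$ is \emph{$H$-smooth} if $\|Ge^{-itH}v\|_{L^2(\R;L^2)}\lesssim\|v\|$. By \cite{Kat2}, this is equivalent to
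\begin{equation}\label{Kato}
\sup_{\eta\ne0}\int_\R\|G(H-\tau-i\eta)^{-1}v\|^2\,d\tau\lesssim\|v\|^2,
\end{equation}
and it holds if $G(H-\zeta)^{-1}G^*$ is bounded uniformly in $\zeta\notin\R$. The next lemma is the method of \cite{RoSc}.

\begin{lemma}\label{lem:CK}
Let $I\ni t_0$ be an interval, $H$ a self-adjoint operator and $B$ a bounded operator. Suppose that $\|Be^{-itH}v\|_{\St(I)}+\|Ge^{-itH}v\|_{L^2(I;L^2)}\lesssim\|v\|$. Then
\[
\Big\|B\int_{t_0}^te^{-i(t-s)H}G^*F(s)\,ds\Big\|_{\St(I)}\lesssim\|F\|_{L^2(I;L^2)}.
\]
\end{lemma}

\begin{proof}
For the integral over all of $I$, compose the first bound with the dual of the second. Since $p>2$, the Christ--Kiselev lemma \cite{ChKi} allows us to truncate the integral.
\end{proof}

\begin{remark}\label{rem:int}
Every admissible pair with $p<\infty$ lies strictly between $(\infty,2)$ and another admissible pair. Suppose that an operator is bounded from $L^2$ or from $\St'(I)$ to $\St(J)$ for all admissible pairs, and has norm $O(\ep)$, $\ep\le1$, for the pair $(\infty,2)$. By interpolation its norm is then $O(\ep^\delta)$ for each admissible pair, with some $\delta>0$ depending on the pair.
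\end{remark}

\subsection{A dispersive estimate for time-decaying potentials}
Potentials whose Hessian decays like $t^{-2}$ occur in Tataru's long time parametrix \cite{Tat}. We need a bound in mixed norms, but only an exponent greater than $n_E/4$. The proof uses wave packets as in \cite{KoTa}, with anisotropic weights of the kind used in hyperbolic dynamics \cite{FaTs}.

\begin{proposition}\label{prop:disp}
There are $\ep>0$ and $M\in\mathbb N$, depending only on $n$, with the following property. Let $T\ge2$ and let $V(t,x)$ be real on $[1,T]\times X$, and bounded and continuous together with its $x$-derivatives. Assume that
\[
\|\partial_x^\alpha V(t)\|_\infty\le\ep t^{-1-|\alpha|/2}\quad(2\le|\alpha|\le M),\qquad\int_1^Tt\|\nabla^2V(t)\|_\infty\,dt\le\ep .
\]
Then the propagator of $-\Delta+V(t)$ satisfies $\|U(T,1)\|_{L^1_E\to L^\infty_E}\lesssim T^{-3n_E/8}$.
\end{proposition}

\begin{proof}
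For $z=(x,\xi)$ put $\tau_zf(y)=e^{i\xi\cdot(y-x)}f(y-x)$ and $\phi^t_z=\tau_z\big((\pi t)^{-n/4}e^{-|y|^2/2t}\big)$. The map $\T_tu(z)=(2\pi)^{-n/2}\la u,\phi_z^t\ra$ is an isometry from $L^2(X)$ into $L^2(X\times X)$. A subscript $E$ denotes the component in $E$. It suffices to estimate $\la U(T,1)u,v\ra$ when $u$ and $v$ are supported in $|x_E-y_0|\le1$ and $|x_E-y_1|\le1$, respectively, for some $y_0,y_1\in E$.

\emph{Step 1: the weights.} Let $x(\cdot)$ be the solution of $\dot x=2\xi$, $\dot\xi=-\nabla V$ that passes through $z$ at time $t$. With $\nu=n+1$, set
\[
a(t,z)=x_E(1)-y_0,\qquad b(t,z)=\frac{x_E(T)-y_1}{T},\qquad w_t=\la a/\sqrt t\ra^{\nu}\la\sqrt t\,b\ra^{-\nu}.
\]
The functions $a$ and $b$ are constant along trajectories. Suppose that two trajectories differ by $(\delta x,\delta\xi)$ at time $t$, and let $\ell=|\delta x|+t|\delta\xi|$. Their difference satisfies
\[
|\delta x(\sigma)-\delta x-2(\sigma-t)\delta\xi|\le2\Big|\int_t^\sigma|\sigma-\sigma'|\,\|\nabla^2V(\sigma')\|_\infty|\delta x(\sigma')|\,d\sigma'\Big|.
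\]
By the integral condition on $V$, the left side is $O(\ep\ell\max(1,\sigma/t))$. Hence
\begin{equation}\label{lin}
\delta a=(\delta x-2(t-1)\delta\xi)_E+O(\ep\ell),\qquad
\delta b=T^{-1}(\delta x+2(T-t)\delta\xi)_E+O(\ep\ell/t).
\end{equation}
In particular, with the other variables fixed,
\[
\int\la b(1,z)\ra^{-2\nu}d\xi_E\lesssim1,\qquad\int\la a(T,z)/\sqrt T\ra^{-2\nu}d\xi_E\lesssim T^{-n_E/2}.
\]
If $\T_t^\perp$ is the transform in the variables of $E^\perp$, then
\[
|\T_Tv(z)|\lesssim T^{-n_E/4}e^{-|x_E-y_1|^2/4T}\int_E|\T_T^\perp v(y,\cdot)(z^\perp)|\,dy,
\]
and similarly for $\T_1u$. Integrating first in $\xi_E$, then in $x_E$ and then in $z^\perp$, we find
\begin{equation}\label{ends}
\|w_1\T_1u\|\lesssim\|u\|_{L^1_E},\qquad\|w_T^{-1}\T_Tv\|\lesssim T^{-n_E/4}\|v\|_{L^1_E}.
\end{equation}
For $1\le t\le Bt\le T$ let $\mathcal K=w_{Bt}\T_{Bt}U(Bt,t)\T_t^*w_t^{-1}$. We shall show that $\|\mathcal K\|$ is bounded locally uniformly in $B$, and that
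\begin{equation}\label{step}
\|\mathcal K\|\le C_nB^{-n_E/4}\quad\text{if }\ep\le\ep(B).
\end{equation}
Fix $B\ge2$ with $C_n\le B^{1/8}$. Iterating \eqref{step}, with one last shorter step, gives $\|w_T\T_TU(T,1)u\|\lesssim T^{-n_E/8}\|w_1\T_1u\|$. Together with \eqref{ends}, this proves the proposition.

\emph{Step 2: localization.} By parabolic scaling we may take $t=1$. The initial time $1$ in the definition of $a$ and in \eqref{lin} then becomes some $t_0\le\min(1,T/2)$. Let $\Phi$ be the flow from time $1$ to time $B$. It preserves measure and is bi-Lipschitz with a constant depending on $B$.

Up to a constant phase, $U(B,1)\tau_z=\tau_{\Phi(z)}U^z$, where $U^z$ is the propagator for the potential
\[
V^z(\sigma,y)=V(\sigma,x(\sigma)+y)-V(\sigma,x(\sigma))-y\cdot\nabla V(\sigma,x(\sigma)).
\]
We have $|\partial^\alpha V^z|\lesssim\ep\la y\ra^{\max(2-|\alpha|,0)}$ for $|\alpha|\le M$. By Gronwall's inequality, $U^z$ is therefore bounded in the norm $\sum_{|\alpha|+|\beta|\le M}\|y^\alpha\partial^\beta f\|$, uniformly in $z$. Thus $\la U(B,1)\phi^1_z,\phi^B_{z'}\ra=O_B(\la z'-\Phi(z)\ra^{-M})$. Also $w_B(\Phi(z))\le w_1(z)$, and $a,b$ are Lipschitz. For large $M$, the kernel of $\mathcal K$ is consequently $O_B(\la z'-\Phi(z)\ra^{-2n-1})$.

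Schur's test now shows that $\mathcal K$ is bounded. It also shows that, for a tiling of phase space by cubes $Q$ of side $R$,
\begin{equation}\label{cubes}
\|\mathcal K\|\le3^{n}\sup_Q\|\one_{\Phi(3Q)}\mathcal K\one_Q\|+O_B(R^{-1}).
\end{equation}
In the term belonging to $Q$, with center $z_Q$, replace $U^{z_Q}$ by $e^{i(B-1)\Delta}$. Also replace $a,b$ by the affine functions that have the linear parts in \eqref{lin} and the correct values on the trajectory of $z_Q$. By Duhamel's formula and \eqref{lin}, this changes the kernel on $\Phi(3Q)\times Q$ by $O_{B,R}(\ep)$.

\emph{Step 3: the free model.} Without the two indicators, the resulting operator is a tensor product. Its factor in $E^\perp$ is a contraction. In $E$, a Gaussian integral gives, for every $M'$ and uniformly in $B\ge1$,
\[
|\la e^{i(B-1)\Delta}\phi_0^1,\phi^B_{(x,\xi)}\ra|\lesssim B^{-n_E/4}\la\xi\ra^{-M'}\la(x-2B\xi)/\sqrt B\ra^{-M'}.
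\]
Use $(a,b)$ as coordinates on $E\times E$ at time $1$, and $(a',b')$ at time $B$. Both Jacobians equal $(2(T-t_0)/T)^{n_E}\simeq1$. A displacement $(x,\xi)$ from the classical trajectory corresponds to $a'-a=x-2B\xi+2t_0\xi$ and $b'-b=(x-2B\xi)/T+2\xi$. Hence the weighted kernel is at most
\[
CB^{-n_E/4}\kappa\Big(\frac{a'}{\sqrt B},\frac a{\sqrt B}\Big)\kappa(b,b'),\qquad
\kappa(\alpha,\beta)=\frac{\la\alpha\ra^\nu}{\la\alpha-\beta\ra^{2\nu}\la\sqrt B\beta\ra^{\nu}}.
\]
Since $\kappa\lesssim\la\alpha-\beta\ra^{-\nu}(\la\sqrt B\beta\ra^{-\nu}+B^{-\nu/2})$, the operator with kernel $\kappa$ has norm $O(B^{-n_E/4})$. Here we used the Hilbert--Schmidt norm for the first term and Young's inequality for the second. The rescaled kernel has norm $O(B^{n_E/4})$. The model operator therefore has norm $O(B^{-n_E/4})$. Choosing $R$ large in \eqref{cubes} and then $\ep$ small proves \eqref{step}.
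\end{proof}

\begin{corollary}\label{cor:short}
Let $V(x)$ be real, bounded and smooth, with $\|\partial^\alpha V\|_\infty\le C_\alpha L^{-1-|\alpha|/2}$ for $|\alpha|\ge2$. Then $\|e^{-it(-\Delta+V)}v\|_{\St(I)}\lesssim\|v\|$ whenever $|I|\le L$, uniformly in $L$.
\end{corollary}

\begin{proof}
For $0<|t|\le cL$ with $c$ small, scaling and Proposition \ref{prop:disp} with $T=2$ give the bound $C|t|^{-n_E/2}$ from $L^1_E$ to $L^\infty_E$. Apply the usual $TT^*$ argument on intervals of length $cL$.
\end{proof}

\section{Smoothing estimates for a cluster}\label{sec:smooth}
Let $Y\subset X$ be a subspace of dimension $n_Y\ge3$. Write $x=(y,z)\in Y\oplus Y^\perp$ and $r=|y|$, and let $\Lambda\ge0$ be the Laplacian on the unit sphere of $Y$. In this section
\[
H=-\Delta+V_0(y)+V_1(y,z)+V_2(z),
\]
where the potentials are real, define bounded forms on $H^1(X)$, and satisfy the following conditions for some $c_0>0$.
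\begin{itemize}
\item[(A1)] $V_0$ is homogeneous of degree $-\mu$ and $V_0\ge c_0r^{-\mu}$.
\item[(A2)] $|\nabla_y^kV_1|\le\ep c_0r^{-\mu-k}$ for $0\le k\le3$.
\item[(A3)] $V_2\ge0$.
\end{itemize}
No angular regularity is required of $V_0$, and no regularity in $z$ is required of $V_1$ or $V_2$.

\begin{theorem}\label{thm:smooth}
There is $\ep_0=\ep_0(n_Y,\mu)>0$ such that, if $\ep\le\ep_0$, the operator
\[
G=r^{-1/2}B_0^{1/4},\qquad B_0=r^{-2}(1+\Lambda)+r^{-\mu},
\]
is $H$-smooth. In particular, $r^{-1}(1+\Lambda)^{1/4}$ and $r^{-1/2-\mu/4}$ are $H$-smooth.
\end{theorem}

For $H=-\Delta$ the angular estimate is known; see \cite{Sug}. It plays here the role that Yafaev's radiation estimates \cite{Yaf} play in many-body scattering theory.

\begin{proof}
Replace $V_0$ by $\min(V_0,kr^{-\mu})$ and $V_2$ by $\min(V_2,k)$. Our constants will not depend on $k\ge c_0$. As $k\to\infty$ the forms increase, so the propagators converge strongly. By Fatou's lemma we may thus assume that $r^\mu V_0$ and $V_2$ are bounded.

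\emph{Step 1: $r^{-1}$ is $H$-smooth.} We use a bounded increasing function of the generator of dilations, in the spirit of \cite{Sof}. Let $A=\frac12(y\cdot D_y+D_y\cdot y)$ and $F(\xi)=\arctan(\xi/4)$. The function $F$ is bounded and analytic in $|\Im\xi|\le2$, and homogeneity gives
\[
\nabla_yF(A)=F(A-i)\nabla_y,\qquad V_0^{1/2}F(A)=F(A-i\mu/2)V_0^{1/2}.
\]
In particular $F(A)$ preserves $H^1(X)$. For $0<a\le1$ we have $-\Im F(\xi-ia)=\int_0^a\Re F'(\xi-it)\,dt\gtrsim a\la\xi\ra^{-2}$. Since $r^\mu V_0$ commutes with $A$, an $H^1$ solution $u=e^{-itH}u_0$ satisfies
\begin{equation}\label{dil}
\frac d{dt}\la F(A)u,u\ra\ge c\|\la A\ra^{-1}\nabla_yu\|^2+cc_0\|\la A\ra^{-1}r^{-\mu/2}u\|^2-|\la[V_1,F(A)]u,u\ra|.
\end{equation}
In the variable $s=\log r$, $A$ is unitarily equivalent to $-i\partial_s$, and $[V_1,F(A)]$ has the kernel
\[
\frac i2\,\frac{V_1(s)-V_1(s')}{s-s'}\,e^{-4|s-s'|}=:e^{-\mu s/2}\kappa(s,s')e^{-\mu s'/2}.
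\]
By (A2), for $j,j'\in\{0,1\}$ the derivative $\partial_s^j\partial_{s'}^{j'}\kappa$ is $O(\ep c_0e^{-3|s-s'|})$, apart from a term $O(\ep c_0)\delta(s-s')$ when $j=j'=1$. So $\kappa$ maps $H^{-1}(\R)$ to $H^1(\R)$ with norm $O(\ep c_0)$, and the last term of \eqref{dil} is absorbed by the second. Finally $\partial_ru=(iA-\frac{n_Y-2}2)r^{-1}u$, whence $\|r^{-1}u\|\lesssim\|\la A\ra^{-1}\nabla_yu\|$. Integrating \eqref{dil} proves the claim.

\emph{Step 2: a radiation estimate.} We now add a large inverse square potential, which will be removed in Step 3. On $L^2(Y)$ put
\[
H_0=-\Delta_y+\gamma r^{-2}+V_0=P^2+B,\qquad K=H_0^{1/2},
\]
where
\[
P=-i\Big(\partial_r+\frac{n_Y-1}{2r}\Big),\qquad B=r^{-2}\Big(\Lambda+\gamma+\frac{(n_Y-1)(n_Y-3)}4\Big)+V_0 .
\]
Regarded as a function of $r$, the operator $B$ satisfies $\mu B\le-rB'\le2B$. In Appendix \ref{app} we fix $\gamma=\gamma(n_Y)$ and show that, for $v\in C_0^\infty(Y\setminus0)$ and each $z$,
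\begin{align}
|\Im\la V_1v,Kv\ra|&\le C\ep c_0\|r^{-(1+\mu)/2}v\|^2,\label{C1}\\
\big|\|r^{-1/2}Kv\|^2-\Re\la H_0v,r^{-1}v\ra\big|&\le C\|r^{-3/2}v\|^2,\label{C2}
\end{align}
where $C$ depends only on $n_Y$.

Let $\hat H=H+\gamma r^{-2}$ and $\Im\zeta>0$. For $u\in C_0^\infty((Y\setminus0)\times Y^\perp)$ and $0<\delta<1/2$, put $f=(\hat H-\zeta)u$ and $v=r^\delta u$. Then
\begin{equation}\label{conj}
r^\delta f=(H_0+V_1-\Delta_z+V_2-\zeta)v+2i\delta r^{-1}Pv-\delta(1+\delta)r^{-2}v.
\end{equation}
We use the multiplier $b=K-P$. This is the usual multiplier for radiation conditions (cf.\ \cite{HeSk}), except that the square root of the energy is replaced by the operator $K$. Since $\|Pv\|\le\|Kv\|$, the Heinz inequality gives $\la bv,v\ra\ge0$.

Apply $-\Im\la\,\cdot\,,bv\ra$ to \eqref{conj}, and write
\[
\mathcal E=\la r^{-1}Bv,v\ra\ge\|r^{-3/2}v\|^2+c_0\|r^{-(1+\mu)/2}v\|^2 .
\]
The operator $-\Delta_z+V_2$ contributes zero, and $-\zeta$ contributes $\Im\zeta\,\la bv,v\ra\ge0$. The contribution of $H_0$ is
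\[
\Im\la H_0v,Pv\ra=-\tfrac12\la B'v,v\ra\ge\tfrac\mu2\mathcal E.
\]
That of $V_1$ is $O(\ep\mathcal E)$, by \eqref{C1} and (A2). Since $K=P+b$, the term $2i\delta r^{-1}Pv$ contributes
\[
\delta\big(\|r^{-1/2}bv\|^2+\|r^{-1/2}Pv\|^2-\|r^{-1/2}Kv\|^2\big)\ge\delta\|r^{-1/2}bv\|^2-C\delta\mathcal E.
\]
Here we used \eqref{C2} and $\Re\la H_0v,r^{-1}v\ra=\|r^{-1/2}Pv\|^2+O(\mathcal E)$. The last term of \eqref{conj} contributes at least $-\frac\delta2\|r^{-1/2}bv\|^2-2\delta\mathcal E$. For $\delta$ and $\ep$ small in terms of $n_Y$ and $\mu$, we obtain
\[
\tfrac\mu4\mathcal E+\tfrac\delta2\|r^{-1/2}bv\|^2\le\|r^{\delta+1/2}f\|\,\|r^{-1/2}bv\|.
\]
Therefore
\begin{equation}\label{rad}
\|r^{\delta-1/2}B_0^{1/2}u\|\lesssim\|r^{\delta+1/2}(\hat H-\zeta)u\|.
\end{equation}
Complex conjugation gives the same bound for $\Im\zeta<0$.

By \eqref{Rellich}, $V_1$ is infinitesimally $H_0$-bounded, so our test functions form a core for $\hat H$. Hence \eqref{rad} holds for all $u\in D(\hat H)$ that vanish for large $r$. If $u\in D(\hat H)$ and $r^{\delta+1/2}(\hat H-\zeta)u\in L^2$, apply it to $\varphi(y/R)u$. The commutator with the cutoff contributes $O(R^{\delta-1/2}\|u\|_{H^1})$, so \eqref{rad} holds for this $u$ as well.

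\emph{Step 3: interpolation.} Let $\hat R=(\hat H-\zeta)^{-1}$, $S_0=r^{\delta-1/2}B_0^{1/2}$ and $S_1=r^{-\delta-1/2}$. By \eqref{rad} and its adjoint, $S_0\hat RS_1$ and $S_1\hat RS_0$ are bounded uniformly in $\zeta\notin\R$. The positive operators $S_0,S_1$ commute, and $(S_0S_1)^{1/2}=G$. The three lines theorem, applied to $S_0^wS_1^{1-w}\hat RS_0^{1-w}S_1^w$, shows that $G\hat RG$ is uniformly bounded. Thus $G$ is $\hat H$-smooth, and $G\hat Rr^{-1}$ is uniformly bounded. The identity
\[
G(H-\zeta)^{-1}=G\hat R+\gamma\,(G\hat Rr^{-1})\,r^{-1}(H-\zeta)^{-1},
\]
Step 1 and \eqref{Kato} complete the proof.
\end{proof}

\section{Orthogonal systems}\label{sec:orth}
In this section $X=X_0\oplus X_1\oplus\dots\oplus X_m$ is an orthogonal decomposition, with $m\ge1$ and $\dim X_j\ge3$ for $j\ge1$. The symbol $x_j$ now denotes the component in $X_j$. Let
\[
H=-\Delta+W,\qquad W=\sum_{\emptyset\ne S\subset\{1,\dots,m\}}W_S,
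\]
where $W_S$ is a real function of $(x_j)_{j\in S}$ that is homogeneous of degree $-\mu$ and smooth away from the origin.

\begin{theorem}\label{thm:orth}
If $G_j=|x_j|^{-1}+|x_j|^{-1/2-\mu/4}$ is $H$-smooth for $1\le j\le m$, then $H$ has the Strichartz property.
\end{theorem}

\subsection{Scales and reduced Hamiltonians}
To a frequency $\lambda\in2^{\mathbb Z}$ we attach the length $\rho=\rho(\lambda)=\max(\lambda^{-1},\lambda^{-2/\mu})$ and the time $T=\rho/\lambda$. They satisfy
\begin{equation}\label{scales}
\lambda\rho=\lambda^2T\ge1,\qquad\rho^{-\mu}\le\lambda^2,\qquad T^{-1}=\max(\rho^{-2},\rho^{-1-\mu/2}).
\end{equation}
Fix frequencies $\lambda_1,\dots,\lambda_m$, with corresponding $\rho_j$ and $T_j$. For $\sigma\ge0$ put $\varrho_j=\lambda_j\max(T_j,\sigma)$ and
\[
W^\sigma=\sum_SW_S\prod_{j\in S}\big(1-\varphi(2x_j/\varrho_j)\big).
\]
With $d_i=\varrho_i+|x_i|$, Leibniz's rule gives
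\begin{equation}\label{prod}
|\partial_{x_1}^{\alpha_1}\cdots\partial_{x_m}^{\alpha_m}W^\sigma|\lesssim d_j^{-\mu}\prod_id_i^{-|\alpha_i|}\qquad\text{whenever }\alpha_j\ne0 .
\end{equation}
Let $\eta_j(\sigma)=\min(\sigma/T_j,(T_j/\sigma)^\mu)\le1$. By \eqref{scales}, $\varrho_j^{-\mu}\le\lambda_j^2\min(1,T_j/\sigma)^\mu$ and $\varrho_j^2\ge\sigma$. Hence, for $\sigma>0$,
\begin{equation}\label{Wbounds}
\lambda_j^{-1}\|\nabla_{x_j}W^\sigma\|_\infty\lesssim\frac{\eta_j(\sigma)}\sigma,\qquad
\|\partial^\alpha W^\sigma\|_\infty\lesssim\sigma^{-1-|\alpha|/2}\sum_j\eta_j(\sigma)\quad(|\alpha|\ge2).
\end{equation}

Next choose a set $\F\subset\{1,\dots,m\}$ of \emph{fast} indices, and a unit vector $\omega_j\in X_j$ for each $j\in\F$. The other indices are \emph{slow}. Fix a real $\beta_0\in C_0^\infty((1/8,3))$ equal to $1$ on $[1/4,2]$. Fix also a real function $g$ with $g(\tau)=\tau^2$ on $[1/8,3]$, $1/8\le g'\le8$ on $\R$, and $g''\in C_0^\infty$. For $j\in\F$ put $s_j=\omega_j\cdot x/\lambda_j$ and $P_j=\omega_j\cdot D/\lambda_j$, and define
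\[
h(D)=-\Delta+\sum_{j\in\F}\lambda_j^2\big(g(P_j)-P_j^2\big),\qquad\beta=\prod_{j\in\F}\beta_0(P_j),\qquad U(t)=e^{-it(h(D)+W^0)}.
\]
Then $h(D)\beta=-\Delta\beta$. Moreover $i[h(D),s_j]=g'(P_j)$ lies between $1/8$ and $8$, so $s_j$ acts as a clock. Let
\[
T_-=\max_{j\in\F}T_j,\qquad T_+=\min_{j\notin\F}T_j,
\]
with $T_+=\infty$ if all indices are fast. The constants below are independent of the $\lambda_j$ and $\omega_j$.

\begin{proposition}\label{prop:red}
For all $E$, all admissible pairs and all intervals with $|I|\le T_+$,
\[
\|\beta U(t)v\|_{\St(I)}\lesssim\|v\|.
\]
\end{proposition}

This is proved in Subsection \ref{sec:red}. We first record the propagation bounds for the clocks.

\begin{lemma}\label{lem:prop}
Let $j\in\F$, and let $\tilde U(t)$ be the propagator from time $0$ to time $t$ of $h(D)+V(t,x)$, where $V$ is real and bounded. For $a\in\R$, $0\le t\lesssim L$ and every $M$,
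\begin{multline}\label{prop}
\|\one(s_j\le a+t/8-L)\,\tilde U(t)\,\one(s_j\ge a)\|\\
+\|\one(s_j\ge a+8t+L)\,\tilde U(t)\,\one(s_j\le a)\|\lesssim(\lambda_j^2L)^{-M},
\end{multline}
uniformly in $V$. The same holds with a factor $\beta$ on either side of $\tilde U(t)$, or on both. Moreover, for $L\ge\lambda_j^{-2}$ and $\nu>1/2$,
\begin{equation}\label{ls}
\int_\R\|\la s_j/L\ra^{-\nu}U(t)v\|^2\,dt\lesssim L\|v\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $j$, and may assume that $\kappa=(\lambda^2L)^{-1/2}\le1$. Let $\phi$ be the inverse Fourier transform of $\varphi$ on $\R$, normalized by $\int\phi=1$. Put $g_\kappa(\tau)=\int g(\tau-\kappa\tau')\phi(\tau')\,d\tau'$. This function is entire, and Taylor's formula gives
\[
\|g-g_\kappa\|_{L^\infty(\R)}=O(\kappa^\infty),\qquad\Im g_\kappa(\tau\pm i\kappa)=\pm\kappa g'(\tau)+O(\kappa^2).
\]
Since $\lambda^2t\lesssim\kappa^{-2}$, replacing $g(P)$ by $g_\kappa(P)$ changes the propagator by $O(\kappa^\infty)$. Conjugation by $e^{\pm\kappa\lambda^2s}$ turns $g_\kappa(P)$ into $g_\kappa(P\pm i\kappa)$ and leaves the rest of the Hamiltonian unchanged. The new propagator $U_\kappa$ therefore satisfies
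\[
\|e^{\kappa\lambda^2s}U_\kappa(t)e^{-\kappa\lambda^2s}\|\lesssim e^{8\kappa\lambda^2t},\qquad
\|e^{-\kappa\lambda^2s}U_\kappa(t)e^{\kappa\lambda^2s}\|\lesssim e^{-\kappa\lambda^2t/8}.
\]
As $e^{-\kappa\lambda^2L}=e^{-1/\kappa}$, \eqref{prop} follows. The kernel of $\beta_0(P)$ decays rapidly in $\lambda^2|s-s'|$, so $\beta$ may be inserted.

By \eqref{prop}, the indicator $\chi$ of any slab $|s-a|\le L$ satisfies $\|\chi U(t)\chi\|\lesssim\la t/L\ra^{-2}$. A $TT^*$ argument gives $\int\|\chi U(t)v\|^2dt\lesssim L\|v\|^2$. Summing over slabs gives \eqref{ls}.
\end{proof}

\subsection{A phase space decomposition}
Fix $j$ and work in $X_j$. Put $\chi_\lambda(x_j)=1-\varphi(x_j/2\rho(\lambda))$. Write $\varphi(\xi)-\varphi(2\xi)$ as a finite sum of functions $\psi_\omega\in C_0^\infty$, where $\omega$ is a unit vector and $\psi_\omega$ is supported in $\{1/2\le|\xi|\le2,\ \omega\cdot\xi\ge1/4\}$. Choose $\phi\in C_0^\infty(\{|x|>1\})$ equal to $1$ for $2\le|x|\le2^{2+2/\mu}$. A \emph{piece} of frequency $\lambda$ is one of the operators
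\[
\Psi_j=\psi_\omega(D_j/\lambda)\chi_\lambda(x_j)\quad\text{(fast)},\qquad
\Psi_j=\la D_j/\lambda\ra^{-2}\phi(x_j/\rho(\lambda))\quad\text{(slow)}.
\]

\begin{lemma}\label{lem:LP}
Let $u\in L^2(X)$ and $2<q<\infty$. With sums over all pieces of all frequencies,
\[
\sum\|\Psi_ju\|^2\lesssim\|u\|^2,\qquad\|u\|_{L^q_E}^2\lesssim\sum\|\Psi_ju\|_{L^q_E}^2 .
\]
\end{lemma}

\begin{proof}
For the slow pieces, the first bound follows from the bounded overlap of the shells $|x_j|\simeq\rho(\lambda)$. For the fast pieces with $\lambda<1$, it follows from $\|[\psi_\omega(D_j/\lambda),\chi_\lambda]\|\lesssim\lambda^{2/\mu-1}$. For $\lambda\ge1$ we may replace $\chi_\lambda$ by $1-\chi_\lambda$. We then use Schur's test and the bound $\|\psi_\omega(D_j/\lambda)\one(|x_j|\simeq R)\|\lesssim(\lambda R)^{3/2}$ for dyadic $R\lesssim\lambda^{-1}$.

For the second bound, telescope $\varphi(D_j/\lambda)\chi_\lambda$ in $\lambda$. This gives $u=\sum A_{\Psi_j}\Psi_ju$ in $L^2$. For a fast piece, $A_{\Psi_j}$ is a smooth cutoff to $|D_j|\simeq\lambda$. For a slow piece,
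\[
A_{\Psi_j}=\varphi(2D_j/\lambda)(\chi_\lambda-\chi_{\lambda/2})(1-\lambda^{-2}\Delta_{x_j}),
\]
because the last factor is a local operator. In this case $|A_{\Psi_j}^*f|\lesssim\one(|x_j|\simeq\rho(\lambda))\,\mathcal Mf$, where $\mathcal M$ is the maximal operator along $X_j$. We use duality and the weighted maximal inequality for the slow pieces, and the weighted Littlewood--Paley inequality \cite{Kur} for the fast ones. They give
\begin{equation}\label{weighted}
\int|u|^2\tilde w\lesssim\sum\int|\Psi_ju|^2\tilde w
\end{equation}
for every weight $\tilde w$ that is uniformly in the Muckenhoupt class $A_1$ on the translates of $X_j$.

Let $w>0$ be a function of $x_E$ of norm one in $L^{(q/2)'}(E)$, and let $1<s<(q/2)'$. By the Coifman--Rochberg theorem \cite[Chapter 7]{Gra}, $\tilde w=(\mathcal Mw^s)^{1/s}\ge w$ is such a weight. It depends only on $x_E$. On functions of $x_E$, $\mathcal M$ is dominated by the maximal operator along the projection of $X_j$ to $E$, so $\|\tilde w\|_{L^{(q/2)'}(E)}\lesssim1$. Apply H\"older's inequality in \eqref{weighted} and take the supremum over $w$.
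\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orth}, assuming Proposition \ref{prop:red}]
Let $u=e^{-itH}u_0$ with $u_0\in D(H)$, and let $\Psi=\Psi_1\cdots\Psi_m$ run over all products of pieces. By Lemma \ref{lem:LP} and Minkowski's inequality, it is enough to show that
\begin{equation}\label{goal}
\sum_\Psi\|\Psi u\|_\St^2\lesssim\|u_0\|^2.
\end{equation}
Each $\Psi$ determines frequencies $\lambda_j$, a set $\F$ and vectors $\omega_j$, and hence a reduced Hamiltonian. Write $\Psi_j=\psi_j\chi_j$, where $\psi_j$ is the Fourier multiplier and $\chi_j$ the spatial cutoff. Put $\psi=\prod\psi_j$ and $\chi=\prod\chi_j$. Since $\beta\Psi=\Psi$ and $\chi W=\chi W^0$,
\begin{equation}\label{eqPsi}
(i\partial_t-h(D)-W^0)\Psi u=\psi[\Delta,\chi]u+[\psi,W^0]\chi u .
\end{equation}
Let $b_j=T_j^{-1/2}(1+|x_j|/\rho_j)^{-(1+\mu)/2}$. We claim that the right side of \eqref{eqPsi} equals $\sum_jb_jF_{\Psi,j}$, where at each time
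\begin{equation}\label{forcing}
\sum_\Psi\|F_{\Psi,j}\|^2\lesssim\|G_ju\|^2.
\end{equation}
The kernels of $\psi_j$ and $\lambda_j^{-1}\nabla_{x_j}\psi_j$ have uniformly bounded integrals against any power of $1+\lambda_j|x_j-x_j'|$. Since $\lambda_j\rho_j\ge1$, we may move powers of $d_j=\rho_j+|x_j|$ across these kernels in Schur's test.

The first term in \eqref{eqPsi} is $\sum_j\psi_j[\Delta,\chi_j]\prod_{i\ne j}\Psi_iu$. By \eqref{scales},
\[
\|b_j^{-1}\psi_j[\Delta,\chi_j]f\|\lesssim T_j^{-1/2}\|\one(|x_j|\simeq\rho_j)f\|\lesssim\|\one(|x_j|\simeq\rho_j)G_jf\|.
\]
We sum the squares over $\Psi_j$ by bounded overlap, and over the other $\Psi_i$ by Lemma \ref{lem:LP}. This gives a contribution of the form \eqref{forcing}.

The second term in \eqref{eqPsi} is
\[
\sum_{J\ne\emptyset}C_J\prod_{i\in J}\chi_i\prod_{i\notin J}\Psi_iu,
\]
where $C_J$ is the iterated commutator of $W^0$ with the $\psi_i$, $i\in J$. The kernel of $C_J$ is the product of the kernels of these $\psi_i$ and a mixed difference of $W^0$. Choose $j\in J$. By \eqref{prod} and the inequality $\lambda_j^{-1}d_j^{-1-\mu}\le b_j^2$,
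\[
\|b_j^{-1}C_Jf\|^2\lesssim\int\lambda_j^{-1}d_j^{-1-\mu}\prod_{i\in J\setminus\{j\}}(\lambda_id_i)^{-2}\,|f|^2\,dx.
\]
On the support of $\chi_i$ we have $\lambda_i\ge\max(|x_i|^{-1},|x_i|^{-\mu/2})$. Summing geometric series in $\lambda_i$, $i\in J$, thus leaves the weight $|x_j|^{-1-\mu/2}\le G_j^2$. Lemma \ref{lem:LP} takes care of $i\notin J$. This proves \eqref{forcing}.

On an interval $I$ with $|I|\le T_+$ we have $\|b_jU(t)v\|_{L^2(I;L^2)}\lesssim\|v\|$. For fast $j$ this is \eqref{ls} with $L=T_j$, and for slow $j$ it follows from $b_j^2\le1/T_+$. Proposition \ref{prop:red} and Lemma \ref{lem:CK} now give
\[
\|\Psi u\|_{\St(I)}^2\lesssim\|\Psi u(t_0)\|^2+\sum_j\|F_{\Psi,j}\|_{L^2(I;L^2)}^2\qquad(t_0\in I).
\]
If $T_+=\infty$, take $I=\R$ and $t_0=0$. Otherwise, as in \cite{StTa}, divide $\R$ into intervals of length $T_+$, average over $t_0$ in each, and add. The first term then becomes $T_j^{-1}\int\|\Psi u\|^2dt$ for some slow $j$, and
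\[
T_j^{-1}\|\Psi u\|^2\lesssim\Big\|\one(|x_j|\simeq\rho_j)G_j\prod_{i\ne j}\Psi_iu\Big\|^2.
\]
Summing over $\Psi$, we bound the left side of \eqref{goal} by $C\|u_0\|^2+C\sum_j\int\|G_ju\|^2dt\lesssim\|u_0\|^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:red}}\label{sec:red}
We argue by induction on the number of fast indices. If $\F=\emptyset$, then $W^0=W^{T_+}$, and \eqref{Wbounds} and Corollary \ref{cor:short} apply. Let $\F\ne\emptyset$, and put $s_*=\min_{j\in\F}|s_j|$. Note that
\begin{equation}\label{diff}
|W^0-W^\sigma|\lesssim\sum_{j\in\F}\lambda_j^2\,\one(|s_j|\le\sigma),\qquad0\le\sigma\le T_+.
\end{equation}
Below, $\delta>0$ depends on the admissible pair and may decrease from line to line.

\emph{Step 1: estimates on one time scale.} We claim that
\begin{align}
\|\beta U(t)v\|_{\St(I)}&\lesssim\|v\|&&\text{if }|I|\le\min(T_-,T_+),\label{one1}\\
\|\one(s_*\ge L)\beta U(t)v\|_{\St(I)}&\lesssim\|v\|&&\text{if }|I|=L,\quad T_-\le L\le T_+.\label{one2}
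\end{align}
For \eqref{one1}, choose $i\in\F$ with $T_i=T_-$. The function $\beta_0(P_i)U(t)v$ solves the reduced equation in which $i$ is slow, with source $[\beta_0(P_i),W^0]U(t)v$. By \eqref{prod} and \eqref{scales}, this source is $O(T_-^{-1}\|v\|)$ in $L^2$. The induction hypothesis and Duhamel's formula give \eqref{one1}.

For \eqref{one2}, let $\Theta=\prod_{j\in\F}(1-\varphi(2s_j/L))$. Then $\Theta W^0=\Theta W^{L/2}$, so
\[
(i\partial_t+\Delta-W^{L/2})\Theta\beta U(t)v=\big([\Delta,\Theta]\beta+\Theta[\beta,W^0]\big)U(t)v.
\]
The operator on the right has norm $O(1/L)$. Indeed $\lambda_j^2L\ge1$, and $\lambda_j^{-1}(\rho_j+|x_j|)^{-1-\mu}\lesssim1/L$ where $|s_j|\ge L/2$. Now use \eqref{Wbounds} and Corollary \ref{cor:short}.

\emph{Step 2: summation in time.} Let $L\ge T_-$ and $\Omega\subset\{s_*\lesssim L\}$. Suppose that $\one_\Omega\beta U(t)$ is bounded from $L^2$ to $\St(I)$ for $|I|=L$ and all admissible pairs. We claim that, for a partition of $\R$ into intervals of length $L$,
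\begin{equation}\label{sumI}
\sum_I\|\one_\Omega\beta U(t)v\|_{\St(I)}^2\lesssim\|v\|^2.
\end{equation}
We may assume that $\Omega\subset\{|s_j|\lesssim L\}$ for one $j\in\F$. Let $t_0\in I$. By \eqref{prop} and Remark \ref{rem:int}, the operator $\one_\Omega\beta U(t-t_0)\one(|s_j|\ge RL)$ maps $L^2$ to $\St(I)$ with norm $O(R^{-\infty})$ for $R\ge1$. Hence
\[
\|\one_\Omega\beta U(t)v\|_{\St(I)}\lesssim\|\la s_j/L\ra^{-1}U(t_0)v\|.
\]
Square this, average over $t_0\in I$ and apply \eqref{ls} to get \eqref{sumI}.

Let $L_k=2^kT_-$, and let $k_0$ be a large constant, to be fixed in Step 3. If $T_+\le4^{k_0}T_-$, the proposition follows from \eqref{one1}. Otherwise, the region $s_*<L_{k_0}$ is handled by \eqref{one1} and \eqref{sumI}, and the region $s_*\ge2^{-k_0}T_+$ by \eqref{one2}. The rest of $X$ is covered by finitely many families, each consisting of disjoint sets
\[
\Omega_k=\{L_k\le|s_j|=s_*<2L_k,\ \ \epsilon_is_i>0\text{ for all }i\in\F\},\qquad k\ge k_0,\quad L_k\le2^{-k_0}T_+.
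\]
A family is specified by $j\in\F$ and by signs $\epsilon_i=\pm1$. We fix one family, and restrict $k$ to a finite range on which our bounds will not depend. Put $\U_kv=\one_{\Omega_k}\beta U(t)v$ for $t\in\R$. Let $\U_{k,I}$ be its restriction to an interval $I$ from a partition of $\R$ into intervals of length $L_k$. By \eqref{one2} and \eqref{sumI},
\begin{equation}\label{single}
\|\U_kv\|_\St^2\le\sum_I\|\U_{k,I}v\|_\St^2\lesssim\|v\|^2 .
\end{equation}
It remains to bound the finite number $\mathcal N=\|\sum_k\U_k\|_{L^2\to\St}$.

\emph{Step 3: interaction of two scales.} We show that
\begin{equation}\label{two}
\|\U_l\U_k^*\|_{\St'\to\St}\lesssim2^{-\delta|l-k|}+2^{-\delta\min(k,l)}.
\end{equation}
By \eqref{single} and symmetry, we may assume that $l-k\ge k_0$. The operator $\U_l\U_k^*$ is convolution in time with
\[
\mathcal G(t)=\one_{\Omega_l}\beta U(t)\beta\one_{\Omega_k}.
\]
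Lemma \ref{lem:prop}, applied to the clock $s_j$, gives an absolute constant $C_1$ such that
\begin{equation}\label{window}
\|\mathcal G(t)\|\lesssim2^{-l}\qquad\text{unless }\ C_1^{-1}L_l\le\epsilon_jt\le C_1L_l.
\end{equation}
Let $t$ lie in this window. We take $t>0$; for $t<0$ the argument is the same, with the direction of time and all signs reversed. For $0\le\sigma\le t$ put
\[
V(\sigma)=W^{c(L_k+\sigma)},\qquad c=\frac1{16(1+C_1)}.
\]
Let $U_1(\sigma)$ and $U_2(\sigma)$ be the propagators, starting at time $0$, of $h(D)+V(\sigma)$ and $-\Delta+V(\sigma)$.

By Duhamel's formula and \eqref{diff}, replacing $U(t)$ by $U_1(t)$ changes $\mathcal G(t)$ in norm by at most
\[
C\sum_{i\in\F}\lambda_i^2\int_0^t\|\one_{\Omega_l}\beta U(t-\sigma)\Pi_i\|\,\|\Pi_iU_1(\sigma)\beta\one_{\Omega_k}\|\,d\sigma,\qquad\Pi_i=\one(|s_i|\le c(L_k+\sigma)).
\]
If $\epsilon_i=1$, then $s_i\ge L_k$ on $\Omega_k$, and the second factor is $O((\lambda_i^2(L_k+\sigma))^{-3})$ by \eqref{prop}. If $\epsilon_i=-1$, then $s_i\le-L_l$ on $\Omega_l$, while $s_i\ge-L_l/2$ on the support of $\Pi_i$. In that case the first factor obeys the same bound. The total change is $O(2^{-2k})$.

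Next, since $h(D)\beta=-\Delta\beta$, \eqref{Wbounds} gives
\[
\|U_1(t)\beta-\beta U_2(t)\|\le\int_0^t\|[V(\sigma),\beta]\|\,d\sigma\lesssim\int_0^\infty\frac{T_-^\mu\,d\sigma}{(L_k+\sigma)^{1+\mu}}\lesssim2^{-\mu k}.
\]
Thus $\mathcal G(t)=\mathcal G_0(t)+O(2^{-\mu k})$ in operator norm for all $t\in\R$. Here $\mathcal G_0(t)=\one_{\Omega_l}\beta^2U_2(t)\one_{\Omega_k}$ in the window, and $\mathcal G_0(t)=0$ outside it.

In the range $\tau=c(L_k+\sigma)$ that occurs, we have $c2^{k_0}T_-\le\tau\le2^{-k_0}T_+$ and $\sum_i\eta_i(\tau)\lesssim(T_-/\tau)^\mu+\tau/T_+$. Both the supremum of this sum and its integral against $d\tau/\tau$ are $O(2^{-\mu k_0}+2^{-k_0})$. Take $1+\sigma/L_k$ as the time variable and $x/\sqrt{L_k}$ as the space variable. For large $k_0$, \eqref{Wbounds} shows that Proposition \ref{prop:disp} applies. Since $\beta$ is convolution with a measure of bounded mass,
\[
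\|\mathcal G_0(t)\|_{L^1_E\to L^\infty_E}\lesssim L_k^{-n_E/2}(L_l/L_k)^{-3n_E/8}.
\]
Interpolation with the $L^2$ bound gives $\|\mathcal G_0(t)\|_{L^{q'}_E\to L^q_E}\lesssim L_k^{-2/p}(L_l/L_k)^{-3/(2p)}$. For $|I|=L_k$ and $|J|=L_l$, convolution with $\mathcal G_0$ therefore maps $\St'(I)$ to $\St(J)$ with norm $O(2^{-(l-k)/(2p)})$.

By this bound and \eqref{single}, convolution with $\mathcal G-\mathcal G_0$ maps $\St'(I)$ to $\St(J)$ boundedly for all admissible pairs. By Remark \ref{rem:int} its norm is $O(2^{-\delta k})$. Hence
\[
\sup_{I,J}\|\U_{l,J}\U_{k,I}^*\|_{\St'\to\St}\lesssim2^{-\delta(l-k)}+2^{-\delta k}.
\]
This is an $\ell^1_I\to\ell^\infty_J$ bound for $\U_l\U_k^*$, and \eqref{single} gives an $\ell^2_I\to\ell^2_J$ bound. Interpolating to $\ell^{p'}_I\to\ell^p_J$ proves \eqref{two}.

\emph{Step 4: summation over the scales.} The second term of \eqref{two} is not summable, but it gives a weak bound. Suppose that $\|v\|=1$ and $\|\U_kv\|_\St>\alpha$ for $M$ values of $k$. For these $k$ choose unit vectors $F_k\in\St'$ with $\la\U_kv,F_k\ra>\alpha$. Use the triangle inequality for $k\le\delta^{-1}\log_2M$, and \eqref{two} for the remaining $k$. This gives
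\[
\alpha M\le\Big\|\sum\U_k^*F_k\Big\|\lesssim\log M+\sqrt M .
\]
Thus $M\lesssim\alpha^{-2}$. Because $p>2$, it follows that
\begin{equation}\label{weak}
\sum_l\|\U_lv\|_\St^p\lesssim\|v\|^2\sup_l\|\U_lv\|_\St^{p-2},
\end{equation}
where the sum and the supremum may be taken over any one set of indices.

Put $\U_{>2k}=\sum_{l>2k}\U_l$. Let $v=\U_{k,I}^*F$ for a single interval $I$, with $\|F\|_{\St'}=1$. For $l>2k$, \eqref{two} gives $\|\U_lv\|_\St\lesssim2^{-\delta k}$. By \eqref{window} and Remark \ref{rem:int}, the part of $\U_lv$ outside the set $\{t:\operatorname{dist}(t,I)\simeq L_l\}$ has norm $O(2^{-\delta l})$. These sets of times have bounded overlap. Hence, by \eqref{weak},
\[
\|\U_{>2k}\U_{k,I}^*F\|_\St\lesssim2^{-\delta k}+\Big(\sum_{l>2k}\|\U_lv\|_\St^p\Big)^{1/p}\lesssim2^{-\delta k}.
\]
So $\U_{>2k}\U_k^*$ maps $\ell^1_I\St'(I)$ to $\St$ with norm $O(2^{-\delta k})$. By \eqref{single} and the disjointness of the $\Omega_l$, it maps $\ell^2_I\St'(I)$ to $\St$ with norm $O(\mathcal N)$. Interpolation gives
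\begin{equation}\label{far}
\|\U_{>2k}\U_k^*\|_{\St'\to\St}\lesssim2^{-\delta k}\mathcal N^{2/p}.
\end{equation}

Finally, $\mathcal N^2=\|\sum_{k,l}\U_l\U_k^*\|_{\St'\to\St}$. The terms with $l>2k$ or $k>2l$ are controlled by \eqref{far} and its adjoint. For the other terms $\min(k,l)\ge|l-k|$, so the right side of \eqref{two} is $O(2^{-\delta|l-k|})$. Since the $\Omega_k$ are disjoint and $p,q\ge2$, we have
\[
\Big\|\sum_l\one_{\Omega_l}f_l\Big\|_\St^2\le\sum_l\|f_l\|_\St^2,\qquad\sum_k\|\one_{\Omega_k}F\|_{\St'}^2\le\|F\|_{\St'}^2 .
\]
Schur's test therefore bounds the sum of these terms by a constant. We conclude that $\mathcal N^2\lesssim1+\mathcal N^{2/p}$, so that $\mathcal N\lesssim1$. \qed

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec:main}
An invertible linear change of variables carries each $L^q_E$ to another space of the same kind and with the same $n_E$, up to a constant factor in the norm. After scaling out the masses we may therefore write
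\begin{equation}\label{gen}
H=-\Delta+\sum_aZ_a|\pi_ax|^{-\mu}\quad\text{on }X=\R^N\otimes\R^d .
\end{equation}
The sum is finite and $Z_a\ne0$. The operator $\pi_a$ is the orthogonal projection onto $X^a=\ell_a\otimes\R^d$, where the $\ell_a$ are distinct lines in $\R^N$. We use nothing else about these lines. In particular, the Hamiltonian with the center of mass removed is also of the form \eqref{gen}.

\begin{proof}[Proof of Theorem \ref{thm1}]
Since $\tilde p'<2<p$, \eqref{inhom} follows from \eqref{hom} by duality and the Christ--Kiselev lemma. For \eqref{hom} we may assume that the sum in \eqref{gen} is not empty. Put $c=\min Z_a>0$, $Y_0=\sum_aX^a$ and $X_0=Y_0^\perp$. For a subspace $Y$ let
\[
V^Y=\sum_{X^a\subset Y}Z_a|\pi_ax|^{-\mu}.
\]

Fix a small $\ep>0$. Consider a chain $Y_0\supsetneq\dots\supsetneq Y_m$ of subspaces, each spanned by some of the $X^a$; we allow $Y_m=\{0\}$. Let $X_j=Y_{j-1}\ominus Y_j$, and let $x_j,y_j$ be the components in $X_j,Y_j$. All these subspaces have dimension divisible by $d$. A \emph{model of depth $m$} is an operator
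\[
H_m=-\Delta+\sum_{j=1}^m\big(V_j(x_j)+R_j(x_j,y_j)\big)+V^{Y_m}
\]
with the following properties. The functions $V_j$ and $R_j$ are real, homogeneous of degree $-\mu$, and smooth on $X_j\setminus0$ and $Y_{j-1}\setminus0$, respectively. If $Y_j=\{0\}$, then $R_j=0$. For $0\le k\le3$,
\begin{equation}\label{model}
V_j\ge c|x_j|^{-\mu},\qquad|\nabla_{x_j}^kR_j|\le\ep|x_j|^{-\mu-k},\qquad|\nabla_{y_j}^kR_j|\le\ep|y_j|^{-\mu-k}.
\end{equation}
The operator $H$ is the model of depth $0$, and no depth exceeds $N$. We choose $\ep\le c/2$ so small that $N\ep\le\ep_0(n',\mu)c/2$ for all $3\le n'\le n$. Then $V_j+R_j\ge\frac c2|x_j|^{-\mu}$, and each application of Theorem \ref{thm:smooth} below is valid with $c_0=c/2$. We prove by induction on $\dim Y_m$ that every model has the Strichartz property.

Suppose first that $Y_m=\{0\}$. For each $j$, apply Theorem \ref{thm:smooth} with $Y=X_j$. The homogeneous part is $V_j$, and the part satisfying (A2) is $\sum_{i\le j}R_i$. The remainder $\sum_{i<j}V_i+\sum_{i>j}(V_i+R_i)$ is non-negative and independent of $x_j$. So $G_j$ is $H_m$-smooth, and Theorem \ref{thm:orth} applies.

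Now let $Y=Y_m\ne\{0\}$, and let $\omega$ be a unit vector in $Y$. Let $Y'$ be the span of those $X^a\subset Y$ that are orthogonal to $\omega$, and put $X'=Y\ominus Y'\ni\omega$. Write $y=x'+y'$ accordingly. The function $R=V^Y-V^{Y'}$ is the sum of the terms of $V^Y$ with $\pi_a\omega\ne0$. There is at least one such term, because the $X^a\subset Y$ span $Y$. Hence $R\ge c|y|^{-\mu}$, and $R$ is smooth near $\omega$.

Choose a smooth function $0\le\zeta\le1$ on $X'\setminus0$ that is homogeneous of degree $0$, equals $1$ near $\omega$, and is supported in a cone where $R$ is smooth. For small $\kappa>0$ set
\begin{align*}
V_{m+1}(x')&=\zeta(x')R(x')+(1-\zeta(x'))\,c|x'|^{-\mu},\\
R_{m+1}(x',y')&=\zeta(x')\,\varphi\Big(\frac{y'}{\kappa|x'|}\Big)\big(R(x'+y')-R(x')\big).
\end{align*}
On the support of $R_{m+1}$ we have $|y'|\le2\kappa|x'|$. Consequently, with $C$ independent of $\kappa$,
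\[
|\nabla_{x'}^kR_{m+1}|\le C\kappa|x'|^{-\mu-k},\qquad
|\nabla_{y'}^kR_{m+1}|\le C\kappa^{1-k}|x'|^{-\mu-k}\le C\kappa^{1+\mu}|y'|^{-\mu-k}
\]
there. For small $\kappa$ we thus obtain a model $H_{m+1}$ with $Y_{m+1}=Y'$. Its potential agrees with that of $H_m$ whenever $y/|y|$ lies in a certain neighborhood of $\omega$. By the induction hypothesis, $H_{m+1}$ has the Strichartz property.

Let $r=|y|$ and $G_0=r^{-1}(1+\Lambda)^{1/4}$, with $\Lambda$ the Laplacian on the unit sphere of $Y$. By Theorem \ref{thm:smooth}, $G_0$ is smooth for both $H_m$ and $H_{m+1}$. The homogeneous parts are $V^Y$ and $V_{m+1}+R_{m+1}+V^{Y'}$, respectively. In both cases the other two parts are $\sum_{j\le m}R_j$ and $\sum_{j\le m}V_j$.

Let $\theta$ be a smooth function of $y/|y|$ supported in the above neighborhood of $\omega$. Multiplication by $\theta$ preserves $H^1(X)$ by Hardy's inequality. As forms on $H^1(X)$,
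\[
H_{m+1}\theta-\theta H_m=r^{-2}[\Lambda,\theta]=G_0\mathcal BG_0,\qquad\mathcal B=(1+\Lambda)^{-1/4}[\Lambda,\theta](1+\Lambda)^{-1/4}.
\]
The operator $\mathcal B$ is bounded, because $[\Lambda,\theta]$ is a first order differential operator on the sphere. Lemma \ref{lem:CK}, applied to
\[
\theta e^{-itH_m}u_0=e^{-itH_{m+1}}\theta u_0+i\int_0^te^{-i(t-s)H_{m+1}}G_0\mathcal BG_0e^{-isH_m}u_0\,ds,
\]
gives $\|\theta e^{-itH_m}u_0\|_\St\lesssim\|u_0\|$. The sphere is compact, so finitely many such $\theta$ form a partition of unity. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $Z_a<0$ and that \eqref{hom} holds with $E=X$ and some $q>2$. Choose $z\perp X^a$ with $\pi_bz\ne0$ for all $b\ne a$. Translation by $Rz$ fixes the term of index $a$ in \eqref{gen}. As $R\to\infty$, it makes the other terms tend to zero strongly as operators from $H^1$ to $H^{-1}$. The translates of $H$ therefore converge to $H^a=-\Delta+Z_a|\pi_ax|^{-\mu}$ in the strong resolvent sense. By Fatou's lemma, $H^a$ also satisfies \eqref{hom}.

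Since $\mu<2$, the operator $-\Delta+Z_a|y|^{-\mu}$ on $X^a$ has a negative eigenvalue, with an eigenfunction $\phi$. If $X=X^a$, this already contradicts \eqref{hom}. Otherwise take $u_0=\phi\otimes f_L$, where $f_L=L^{-(n-d)/2}f(\cdot/L)$ and $f$ is a Gaussian on $(X^a)^\perp$. The norm $\|u_0\|$ is independent of $L$, whereas
\[
\|e^{-itH^a}u_0\|_{L^p([0,L^2];L^q)}\gtrsim L^{2/p-(n-d)(1/2-1/q)}=L^{d(1/2-1/q)}\to\infty .\qedhere
\]
\end{proof}

\appendix
\section{Proof of the commutator bounds \eqref{C1} and \eqref{C2}}\label{app}
We work in $L^2(Y)$, with $r^\mu V_0$ bounded. The space $\mathcal D=C_0^\infty(Y\setminus0)$ is a core for $H_0$ when $\gamma\ge1$ \cite[Theorem X.30]{RS}. We use two facts about injective m-accretive operators $A,A'$ on a Hilbert space, both with constants independent of the operators.
\begin{itemize}
\item If $D(A)=D(A')$ and $\|Av\|\simeq\|A'v\|$, then $\|A^\theta v\|\simeq\|A'^\theta v\|$ for $0\le\theta\le1$ (Kato \cite{Kat1}).
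\item For $\theta>0$, $\int_0^\infty s^{2\theta-1}\|A^{\theta/2}e^{-sA^{1/2}}v\|^2ds\lesssim\|v\|^2$ (McIntosh \cite{McI}).
\end{itemize}

On $\mathcal D$ put $H_a=r^aH_0r^{-a}=H_0+2ar^{-1}\partial_r+c_ar^{-2}$. For real $a$,
\[
\Re\la H_av,v\ra=\|Kv\|^2-a^2\|r^{-1}v\|^2 .
\]
Taking $a=-1$ and replacing $v$ by $r^{-1}v$, we get $\Re\la H_0v,r^{-2}v\ra=\|Kr^{-1}v\|^2-\|r^{-2}v\|^2$. For $\gamma\ge2$ it follows that
\begin{equation}\label{Rellich}
\gamma\|r^{-2}v\|+\gamma^{1/2}\|Kr^{-1}v\|\le4\|H_0v\|.
\end{equation}
We fix $\gamma\ge4$, depending only on $n_Y$, so large that $\|(H_a-H_0)v\|\le\frac12\|H_0v\|$ for all complex $|a|\le3$. For real $|a|\le2$, the operator $H_a$ with domain $D(H_0)$ is then injective and m-accretive, and $\|H_av\|\simeq\|H_0v\|$.

For $v\in\mathcal D$ and $\tau>0$, the identity $r^a(H_0+\tau)^{-1}v=(H_a+\tau)^{-1}r^av$ holds for imaginary $a$. By analytic continuation it holds for all $|a|\le2$. The holomorphic functional calculi of $H_0$ and $H_a$ are therefore intertwined by $r^a$. Let $v_s=e^{-sK}v$. Then $r^aK^jv_s\in D(H_0)$ for $s>0$, $j\ge0$ and $|a|\le2$, and the two facts above give
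\begin{equation}\label{square}
\int_0^\infty s^{2\theta-1}\|K^\theta r^av_s\|^2\,ds\lesssim\|r^av\|^2,\qquad\theta\in\{\tfrac12,1\},\quad|a|\le2.
\end{equation}
The semigroup $e^{-sH_a^{1/2}}$ is bounded and analytic, and tends to zero strongly as $s\to\infty$. This justifies the limits at $s=0$ and $s=\infty$ below.

To prove \eqref{C1}, let $a=(1+\mu)/2$, $g_s=r^{-a}v_s$ and $\mathbf w=r^{2a}\nabla_yV_1$. Then
\[
-\frac d{ds}\Im\la V_1v_s,Kv_s\ra=\Im\la V_1v_s,H_0v_s\ra=\Im\la g_s\mathbf w,\nabla g_s\ra .
\]
Up to sign, the right side is the quadratic form of the symmetric operator $L=\frac12(\mathbf w\cdot D+D\cdot\mathbf w)$. By (A2), $\|Lg\|\lesssim\ep c_0\|Kg\|$. The Heinz inequality then gives $|\la Lg,g\ra|\lesssim\ep c_0\|K^{1/2}g\|^2$. Integrating in $s$ and using \eqref{square} with $\theta=1/2$ proves \eqref{C1}.

To prove \eqref{C2}, let $w=r^{-1}$ and $Q(s)=\Re\la H_0v_s,wv_s\ra-\la wKv_s,Kv_s\ra$. Differentiating twice, we find
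\[
Q''(s)=\Re\la H_0^2v_s,wv_s\ra-\la wH_0v_s,H_0v_s\ra=\Re\la H_0v_s,[H_0,w]v_s\ra .
\]
For $f\in\mathcal D$, integration by parts in $r$ gives the Morawetz identity
\[
\Re\la H_0f,[H_0,w]f\ra=-2\la w''Pf,Pf\ra+\tfrac12\la w''''f,f\ra+\la w'B'f,f\ra .
\]
Since $0\le-rB'\le2B$, the right side is $O(\|Kr^{-3/2}f\|^2)$. By \eqref{Rellich}, both sides of this estimate are continuous for the graph norm of $r^{-1/2}f$ in $D(H_0)$. The estimate thus extends to $f=v_s$. By \eqref{square} with $\theta=1$,
\[
|Q(0)|=\Big|\int_0^\infty sQ''(s)\,ds\Big|\lesssim\|r^{-3/2}v\|^2,
\]
which is \eqref{C2}. \qed

\end{document}
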